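# The limit law for the maximum of the characteristic polynomial of a random permutation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M_n$ be the maximum on the unit circle of the log-modulus of the characteristic polynomial of a random permutation matrix. It was known up to an error $o(\log\log n)$. We show that this error has exact order $\sqrt{\log\log n}$ and is asymptotically Gaussian. We then find an explicit random centering around which $M_n$ is tight, and prove that the remaining fluctuation, given the approximate cycle lengths, is Gumbel. The results hold for uniform and Ewens permutations, and conditionally on the number of cycles. We also prove a central limit theorem for the quenched probability that Brownian motion stays above a Brownian wall.

## 1. Introduction

Put $\mathbb T=\mathbb R/\mathbb Z$, $e(t)=e^{2\pi it}$ and $f(t)=\log|1-e(t)|$. If the $n\times n$ permutation matrix $P_n$ has cycle lengths $j_1\le\dots\le j_k$, then
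$$M_n=\max_{|z|=1}\log|\det(I-zP_n)|=\max_{t\in\mathbb T}\sum_{i\le k}f(j_it).$$
Let $\mathbb P_{n,k}$ be the uniform law on permutations with $k$ cycles, and let $L=\log n$. Throughout, $k=k_n$ is any sequence for which $\kappa=k/L$ stays in a compact subset of $(0,\infty)$. All results are therefore uniform on such sets.

Let $\lambda(s)=\log\int_{\mathbb T}e^{sf}=\log\{\Gamma(1+s)/\Gamma(1+s/2)^2\}$. Let $s>0$ solve $s\lambda'(s)-\lambda(s)=1/\kappa$, and write
$$\lambda=\lambda(s),\qquad \lambda'=\lambda'(s),\qquad \sigma=s\sqrt{\lambda''(s)},\qquad \beta=1/(\kappa\sigma).$$
For independent standard Brownian motions $B,W$, let
$$F_T(\beta)=-\log\mathbb P(1+B_t\ge\beta W_t\text{ for }0\le t\le T\mid W).$$
Mallein and Miłoś [MM1] proved that $F_T(\beta)/\log T\to\gamma(\beta)$ almost surely and in $L^1$, where $\gamma$ is convex and $\gamma\ge1/2$.

### Previous results

Cook and Zeitouni [CZ] proved that $M_n/L\to0.652\ldots$ for uniform permutations. Cook and Gu [CG] found the second-order term for a Poissonian model and conjectured it for permutations. The best previous result, which proves their conjecture, is due to Lu [Lu]: under $\mathbb P_{n,k}$,
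$$sM_n=L+\lambda k-(2\gamma(\beta)+\tfrac12)\log L+o_{\mathbb P}(\log L).\tag{1.1}$$
That paper leaves open both tightness and the limit law.

For the circular $\beta$-ensembles, these two further steps are the content of [CMN], [PZ] and [LNPZ], which settle the random matrix part of the Fyodorov–Hiary–Keating conjecture. Permutations instead resemble a branching random walk in a time-random environment. For that model the analogue of (1.1) is in [MM2], and Kriechbaum [K] proved tightness around an explicit random centering when the steps are Gaussian.

### New results

The function $\tau>0$ below is defined in Theorem 4.

**Theorem 1 (limit law).** Under $\mathbb P_{n,k}$,
$$\frac{sM_n-L-\lambda k+(2\gamma(\beta)+\frac12)\log L}{\tau(\beta)\sqrt{2\log L}}\ \Longrightarrow\ \mathcal N(0,1).$$

So no function of $n$ and $k$ centers $M_n$ to order one. The next theorem gives a centering that does. Put $T=\lfloor k/2\rfloor$, and for a real sequence $w$ let
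$$\Pi(w)=\mathbb P(B_i+w_i\ge0\text{ for }i=1,\dots,T).$$
Set $w_i^+=(\log j_i-i/\kappa)/\sigma$ and $w_i^-=(\log(j_{k-i}/n)+i/\kappa)/\sigma$. Define
$$\mathfrak m_n=\frac1s\Big(L+\lambda k-\tfrac12\log L+\log\Pi(w^+)+\log\Pi(w^-)\Big).$$

**Theorem 2 (tightness).** Under $\mathbb P_{n,k}$, the sequence $M_n-\mathfrak m_n$ is tight.

Let $r=r_n$ be integers with $r\to\infty$ and $r=o(\log L)$. Consider the cycles not containing the element $1$. Let $\mathcal G_n$ record their lengths $j\le e^r$ exactly, and their longer lengths only through $\lceil r\log j\rceil$. Let $\mathfrak g_n$ be the conditional $e^{-1}$-quantile of $M_n$ given $\mathcal G_n$.

**Theorem 3 (Gumbel law).** Under $\mathbb P_{n,k}$, the sequence $\mathfrak g_n-\mathfrak m_n$ is tight, and
$$\sup_{v\in\mathbb R}\Big|\mathbb P_{n,k}\big(s(M_n-\mathfrak g_n)\le v\mid\mathcal G_n\big)-e^{-e^{-v}}\Big|\to0\quad\text{in probability.}$$

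We do not prove that the shift $\mathfrak g_n-\mathfrak m_n$ itself converges in law.

**Theorem 4 (Brownian wall).** There is a continuous function $\tau:(0,\infty)\to(0,\infty)$ such that, locally uniformly in $\beta>0$,
$$\mathbb EF_T(\beta)=\gamma(\beta)\log T+O(1),\qquad \frac{F_T(\beta)-\gamma(\beta)\log T}{\tau(\beta)\sqrt{\log T}}\Longrightarrow\mathcal N(0,1).$$

**Corollary.** Under the Ewens law with parameter $\theta>0$, Theorems 1–3 hold with $k$ equal to the random number of cycles. In Theorem 1 the constants $s,\lambda,\beta$ may be evaluated at $\kappa=\theta$. The case $\theta=1$ is the uniform permutation.

*Proof.* Given $k$, the Ewens law is $\mathbb P_{n,k}$, and $k/L=\theta+O_{\mathbb P}(L^{-1/2})$. Since $s$ minimizes $(L+k\lambda(s))/s$, moving $s$ by $O(L^{-1/2})$ changes this quantity by $O(1)$. Finally, $\gamma$ is locally Lipschitz and $\tau$ is continuous. ∎

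### Method and credit

Conditioning on coarse cycle counts and removing major arcs go back to [CZ]. From [Lu] we take the use of phase cells and three short arguments, reproved in Section 4: inserting a long cycle, the density bound for spacings, and the entropy bound on major arcs. Centering by a barrier probability, and comparing such probabilities up to polynomial factors, are ideas from [K]. The use of the Harris and Prékopa inequalities for random walls is from [MM1].

There are three main new ingredients.

- A contraction across scales (Lemma 5) gives both Theorem 4 and ballot estimates that are sharp up to constants.
- A bound for any number of angles treats all linear relations among them at once (Proposition 13(a)).
- An entropy argument excludes small linear relations among the locations of distinct peaks (Proposition 13(b)). This makes the peaks asymptotically Poisson.

Besides textbook results, we use the following.

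- **Harris.** Increasing functions of the increments of $B$ are positively correlated.
- **Sakhanenko [S].** For fixed $m>2$, independent centered variables $\xi_i$ can be coupled with independent centered Gaussians $\eta_i$ of the same variances so that $\mathbb E\max_j|\sum_{i\le j}(\xi_i-\eta_i)|^m\le C_m\sum\mathbb E|\xi_i|^m$.
- **Erdős–Turán–Koksma [KN].** A probability measure $\pi$ on $\mathbb T^m$ has discrepancy at most $C_m(R^{-1}+(\log R)^m\max_{0<|h|_\infty\le R}|\hat\pi(h)|)$, for $R\ge2$.
- **Bernstein.** A polynomial of degree $d$ satisfies $\|P'\|_\infty\le d\|P\|_\infty$ on the unit disk.

Constants $c,C$ may change from line to line. We write $|E|$ for Lebesgue measure and $\|t\|$ for the distance from $t$ to $\mathbb Z$.

## 2. The Brownian wall

Let $Z=B+\beta W$, and let $\mathbf P,\mathbf E$ refer to $B$ with $W$ fixed. The letter $\Xi$ denotes a function of $W$, changing from line to line, each of whose moments is bounded uniformly in all indices and locally uniformly in $\beta$. Put
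$$H_T(a,x)=\mathbf P(x+Z_t-Z_a\ge0,\ a\le t\le T),\qquad U(T)=H_T(1,1).$$
Then $-\log U(T+1)$ has the law of $F_T(\beta)$. Define
$$I_i=[4^i,4^{i+1}],\qquad \Delta_i=2^{-i}(Z_{4^{i+1}}-Z_{4^i}),\qquad z_i=2^{-i}(1+Z_{4^i}-Z_1),$$
$$G_i=\{Z_t-Z_{4^i}\ge-2^i\text{ on }I_i,\ \Delta_i\ge1\},\qquad \zeta_i=-\log\mathbf P(G_i).$$

The $\zeta_i$ are iid and have all moments. To see this, let $A$ be the $\frac13$-Hölder constant of $W$ on $[1,4]$. A polygonal interpolation $\varphi$ of $t-1-\beta(W_t-W_1)$, with mesh of order $(1+A)^{-3}$, has error at most $1/2$ and $\int\varphi'^2\le C(1+A)^6$. The event $\|B-B_1-\varphi\|_\infty\le1/2$ implies $G_0$. The Cameron–Martin formula then gives $\zeta_0\le C(1+A)^6$.

**Lemma 5.** For $4^i\le T$, put $h_i(x)=H_T(4^i,2^ix)$ and $\rho_i=\sum_{l\ge0}2^{-l}(1+\zeta_{i+l})$. Let $\mathcal S_i$ be the event defining $U(4^i)$. Then:

(a) $h_i(x)\le e^{\rho_i|x|}h_i(1)$ for all real $x$.

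(b) $\log\mathbf E[e^{\theta z_i}\mid\mathcal S_i]\le\Xi(1+\theta^2)$ simultaneously for all $\theta\ge0$.

(c) $|\log U(T)-\log U(4^i)-\log h_i(1)|\le\Xi$.

*Proof.* (a) Since $h_i$ is increasing, it suffices to show that
$$\rho_i^*:=\sup_{x\ge1}\log\frac{h_i(x+1)}{h_i(x)}\le\rho_i.$$
If $T<4^{i+1}$, then $h_i(1)\ge e^{-\zeta_i}$, so $\rho_i^*\le\zeta_i$.

Otherwise let $g(x)=\mathbf Eh_{i+1}((x+\Delta_i)/2)$, which is at least $h_i(x)$. For $x\ge1$ we have $h_i(x)\ge\mathbf E[h_{i+1}((x+\Delta_i)/2);G_i]$, and $(x+\Delta_i)/2\ge1$ on $G_i$. Harris' inequality gives
$$h_i(x)\ge e^{-\zeta_i}g(x),\qquad h_i(x)\ge e^{-\zeta_i-\rho^*_{i+1}}g(x+2).$$
Since $\Delta_i$ is Gaussian with variance $3$, the function $e^{x^2/6}g(x)$ is a Laplace transform, hence log-convex. Thus $g(x+1)\le e^{1/6}\sqrt{g(x)g(x+2)}$, and
$$\rho_i^*\le\tfrac12\rho_{i+1}^*+\zeta_i+\tfrac16.$$
Iterating proves (a).

(b) Harris' inequality and the Markov property give
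$$U(T)\ge U(4^i)\,\mathbf P(z_i\ge1)\,h_i(1),\qquad-\log\mathbf P(z_i\ge1)\le\Xi.\tag{2.1}$$
In particular $U(4^i)/U(4^{i+1})\le e^{\Xi}$. Let $\psi_i$ be the left side of (b). Since $z_{i+1}=(z_i+\Delta_i)/2$, Jensen's inequality gives
$$\psi_{i+1}\le\log\frac{U(4^i)}{U(4^{i+1})}+\tfrac12\psi_i+\log\mathbf Ee^{\theta\Delta_i/2}\le\tfrac12\psi_i+\Xi(1+\theta^2).$$
Iterate from $\psi_0=\theta$.

(c) One inequality is (2.1). For the other, write $U(T)=\mathbf E[h_i(z_i);\mathcal S_i]$, apply (a), and then apply (b) with $\theta=\rho_i$. ∎

### Proof of Theorem 4

Let $F(l,m)=-\log H_{4^m}(4^l,2^l)$. It depends only on the increments of $W$ in $[4^l,4^m]$, and its law depends only on $m-l$. We have
$$0\le F(l,m)\le\sum_{l\le i<m}\zeta_i,\qquad|F(0,m)-F(0,l)-F(l,m)|\le\Xi.\tag{2.2}$$
By monotonicity in $T$ it suffices to treat $F(0,m)$. Fekete's lemma, used in both directions, gives $\mathbb EF(0,m)=\gamma m\log4+O(1)$. The constant is identified by [MM1].

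*The limit.* Cut $[0,m]$ into pieces of length $b$, the last possibly shorter. Reassemble them by merging neighbors in pairs, in successive rounds. Round $j$ has $O(m/(2^jb))$ merges, and their errors in (2.2) are independent. The centered total error therefore has $L^2$ norm at most
$$C\sum_j\sqrt{m/(2^jb)}\le C\sqrt{m/b}.$$
So $m^{-1/2}(F(0,m)-\mathbb EF(0,m))$ is within $Cb^{-1/2}+o(1)$ in $L^2$ of a normalized iid sum. Let $m\to\infty$ and then $b\to\infty$. It follows that $\operatorname{Var}F(0,m)/m$ converges to a limit $\tau^2\log4$ and that the central limit theorem holds, both locally uniformly in $\beta$. By Prékopa's theorem $F(0,b)$ is convex in $\beta$, hence continuous. So $\tau$ is continuous.

*Positivity.* Let $T=4^m$. Let $g(\theta)$ be the mean of $F(0,m)$ after $\theta(\sqrt t-1)$ is added to $Z_t$ for $t\ge1$. By Prékopa's theorem, $g$ is convex. Regard the added function as a shift of $W$. The Cameron–Martin formula and Cauchy–Schwarz give
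$$|g(\theta)-g(0)|^2\le\operatorname{Var}F(0,m)\,\big(e^{\theta^2\log T/(4\beta^2)}-1\big).$$
Letting $\theta\downarrow0$ bounds $|g'(0+)|$. By convexity, for every $\theta>0$,
$$g(0)-g(\theta)\le\frac{\theta}{2\beta}\sqrt{\log T\cdot\operatorname{Var}F(0,m)}.$$
The shifted process survives if $G_0$ holds and $Z_t-Z_{4^i}\ge-\theta2^{i-1}$ on each $I_i$, $1\le i<m$. These events are independent. For $i\ge1$ the mean of minus their log-probability tends to $0$ as $\theta\to\infty$, by dominated convergence. For a large fixed $\theta$ we get $g(\theta)\le\frac14\log T+C$, whereas $g(0)\ge\frac12\log T-C$. Hence $\tau>0$. ∎

## 3. Ballot estimates up to constants

Let $T$ be a large integer, let $N$ be the largest power of $4$ with $N\le T/2$, and write $U=U(T)$. Call a continuous path $W$ *$K$-good* if
$$\sum_{l\le i}\zeta_l+\rho_i^2+4^{-i}\max_{t\le4^{i+1}}W_t^2\le K(i+1)\quad\text{for all }i\ge0,\tag{3.1}$$
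and, with $4^m=N$,
$$U(N)\le KU,\qquad\mathbf E[e^{z_m}\mid\mathcal S_m]\le K,\qquad\max_{t\le T}|W_t|\le K\sqrt T.\tag{3.2}$$
By Section 2, the law of large numbers and a union bound, a Brownian path is $K$-good with probability tending to one as $K\to\infty$, uniformly in $T$.

In this section $W$ is $K$-good, constants depend on $K$, and the horizon $T'$ is either $N$ or $T$. By (3.1), $U\ge T^{-C}$. Constraints at times beyond $T'$ are void. The bounds below then hold trivially for starting times beyond $T'$.

**Lemma 6.** Let $a=4^i$ and $x\ge0$, and let $\mathcal C(a,x)=\{x+Z_t-Z_a\ge-t^{2/5},\ a\le t\le T'\}$. Then:

(a) $\mathbf P(\mathcal C(a,x))\le(1+a+x)^CU$.

(b) For $z\ge1$, $\ \mathbf P\big(\mathcal C(a,x),\ Z_t-Z_a<t^{2/5}-z\text{ for some }t\in[a,T']\big)\le(1+a+x)^Cz^{-c}U$.

*Proof.* We may assume $x\ge\sqrt a$.

*The flat barrier.* Use the functions $h_l$ for the horizon $T'$. We have $e^{-\sum_{j<l}\zeta_j}h_l(1)\le U(T')\le\mathbf Eh_l(z_l)$. By Lemma 5(a) and (3.1), $h_l(1)=e^{O(l+1)}U$. Take the least $l\ge i$ with $2^l\ge x$, drop the constraints before time $4^l$, and use Lemma 5(a) again. This gives
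$$(1+a)^{-C}U\le H_{T'}(a,x)\le(1+a+x)^CU.\tag{3.3}$$
Let $b_l=2^{-l}(B_{4^{l+1}}-B_{4^l})$, and let $\mathcal E$ be the event defining $H_{T'}(a,x)$. For $l\ge i$, drop the constraints before time $4^{l+1}$ and apply (3.3) at that time. Cauchy–Schwarz and the lower bound in (3.3) give
$$\mathbf E[e^{b_l}\mid\mathcal E]\le(1+4^l+x)^C.\tag{3.4}$$

(a) For $j\ge i$, let $\varphi_j$ vanish up to time $4^j$ and increase linearly by $10\cdot4^{2l/5}$ on each $I_l$, $l\ge j$. Then $\varphi_j(t)\ge3t^{2/5}$ for $t\ge4^{j+1}$, and
$$\int\varphi_j'\,dB=\sum_{l\ge j}c_lb_l,\qquad\int\varphi_j'^2=3\sum_{l\ge j}c_l^2,\qquad c_l=\tfrac{10}3\,2^{-l/5}.$$
Take the least $j\ge i$ with $\sum_{l\ge j}c_l\le1$. Let $\mathcal E$ be the flat event with starting height $x+4^{j+1}$. Then $\mathcal C(a,x)\subset\{Z+\varphi_j\in\mathcal E\}$. By the Cameron–Martin formula and Hölder's inequality,
$$\mathbf P(\mathcal C(a,x))\le\mathbf P(\mathcal E)\prod_{l\ge j}\mathbf E[e^{b_l}\mid\mathcal E]^{c_l}\le(1+a+x)^CU.$$

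(b) By (a), the proof of (3.4) now applies to $\mathcal C=\mathcal C(a,x)$. The Cameron–Martin formula and Jensen's inequality give, for $j\ge i$,
$$\mathbf P(Z-\varphi_j\in\mathcal C)\ge\mathbf P(\mathcal C)\exp\Big(-C\sum_{l\ge j}c_l\log(1+4^l+x)\Big)\ge\mathbf P(\mathcal C)\big(1-C(1+x)2^{-j/6}\big).$$
The event on the left is contained in $\mathcal C$. On it, $Z_t-Z_a\ge t^{2/5}-x-2\cdot4^{j+1}$ throughout $[a,T']$. If $z\ge16(a+x)$, take the largest $j$ with $x+2\cdot4^{j+1}\le z$. For smaller $z$, (b) follows from (a). ∎

Call a sequence $(w_i)_{0\le i\le T}$ *$K$-good* if some $K$-good path $W$ satisfies
$$|w_{\lfloor t\rfloor}-\beta W_t|\le K(1+t)^{1/4}\qquad(0\le t\le T).$$
Let $a\ge0$ be an integer, and let $\xi_i$, $i>a$, be independent with
$$|\mathbf E\xi_i|+|\operatorname{Var}\xi_i-1|\le Ci^{-2},\qquad\mathbf E|\xi_i|^m\le C_m\ \text{ for all }m.\tag{3.5}$$
Put $\mathsf S_i=w_i-w_a+\sum_{a<l\le i}\xi_l$, stopped at $T'$, and
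$$\mathcal D(x)=\{\mathsf S_i\ge-x-Ki^{1/3},\ a<i\le T'\},$$
$$\mathcal R(z)=\{\mathsf S_i\ge i^{3/8}-z\text{ and }|\xi_i|\le z+i^{1/20},\ a<i\le T'\}.$$

**Lemma 7.** Let $w$ be $K$-good, with any associated path $W$. For large $T$, $x\ge0$ and $z\ge1$:

(a) $\mathbf P(\mathcal D(x))\le(2+a+x)^CU$.

(b) $\mathbf P(\mathcal D(x)\setminus\mathcal R(z))\le(2+a+x)^Cz^{-c}U$.

(c) If $a=0$, then $\mathbf P(\mathcal R(z))\ge cU$ for a large constant $z$. If $T'=N$ and $A>0$ is given, we may also require $A\sqrt N\le\mathsf S_N\le z\sqrt N$, with $c,z$ depending on $A$.

(d) $cU\le\Pi(w)\le CU$.

*Proof.* On each block $I_l$ with $4^l\ge a$, independently, couple the $\xi_i$ with the increments of $B$ by Sakhanenko's theorem. Call the block *bad* if the partial sums in it deviate from those of $B$ by more than $4^{l/4}$ at some real time, or if some $|\xi_i|$ in it exceeds $4^{l/20}$. A block is bad with probability at most $C4^{-ml}$, where $m$ is a constant as large as we wish.

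Let $b\ge a$ be a power of $4$. If no block after time $b$ is bad, then
$$|\mathsf S_{\lfloor t\rfloor}-\mathsf S_b-(Z_t-Z_b)|\le Ct^{1/4}\qquad(b\le t\le T').\tag{3.6}$$
In that case $\mathcal D(x)$ implies $\mathcal C(b,x+|\mathsf S_b|+C)$. Every $L^j$ norm of $\mathsf S_b$ is $O(b)$. Lemma 6(a), applied given the past, and Cauchy–Schwarz therefore give
$$\mathbf P(\mathcal D(x),\text{ no bad block after }b)\le(1+b+x)^CU,$$
$$\mathbf P(\mathcal D(x),\text{ the last bad block ends at }b)\le b^{-1}(2+x)^CU.\tag{3.7}$$
Use the first bound for the least admissible $b$, and sum the second over $b$. This proves (a).

(b) Fix a small $\eta>0$. By (a) we may assume that $z$ is large and $2+a+x\le z^\eta$. Take $b\ge a$ of order $z^\eta$. By (3.7), we may discard the case of a bad block after $b$. By the same Cauchy–Schwarz argument, we may discard the case that $|\xi_i|>\sqrt z$ for some $i\le b$. In the remaining case $|\mathsf S_i|\le z/4$ for $i\le b$, and $\mathcal R(z)$ can fail only through the barrier after time $b$. By (3.6), the event in Lemma 6(b) then occurs from time $b$, with $z/2$ in place of $z$. Its probability is at most $Cz^{C\eta-c}U$, which suffices for small $\eta$.

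(c) Let $\mathcal E$ be the event defining $U(T')$. If $T'=N=4^m$, intersect it with $\{A+1\le z_m\le A'\}$. By Harris' inequality and (3.2), $\mathbf P(\mathcal E)\ge c_0U$ for a large $A'$.

As in (3.7), the part of $\mathcal E$ with a bad block after $b$ has probability at most $CU/b$. Fix a large $b$. By (3.3) and Cauchy–Schwarz, the part with $\max_{i\le b}|\mathsf S_i|+|Z_b-Z_1|>x'$ has probability at most $c_0U/4$ for a large $x'$. On the rest of $\mathcal E$, (3.6) gives the endpoint condition and $\mathcal D(x)$ for a constant $x$. Now subtract (b).

(d) Take Gaussian $\xi_i$. The upper bound is (a). On $\mathcal R(z)$ we have $|\xi_1|\le z+1$, so raising $\xi_1$ by $z+|w_0|$ changes the density by a bounded factor. It also produces the event defining $\Pi(w)$. So (c) gives the lower bound. ∎

## 4. The harmonic model and its environment

### 4.1 Removing one cycle

Put $q=k-1$. A *harmonic* sample from a set of integers takes the value $j$ with probability proportional to $1/j$.

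List the cycles not containing $1$ in uniformly random order. If $\sum J_i<n$, exactly $(n-1)!/(J_1\cdots J_q)$ listed permutations have lengths $J_1,\dots,J_q$. So these lengths are iid harmonic samples from $[1,e^{\lceil L\rceil}]$, conditioned on
$$J_0:=n-\sum_{i=1}^qJ_i>0.$$
We call the unconditioned law the *harmonic model*. In it,
$$\mathbb P(J_0>0)\ge c,\qquad\limsup_n\mathbb P(|J_0|\le\varepsilon n)\le C\sqrt\varepsilon.\tag{4.1}$$
For the first bound, all samples are at most $\delta n$ with probability at least $c(\delta)$, and their conditional mean total is then at most $C\delta n$. For the second, the samples below $\sqrt\varepsilon n$ have mean total at most $C\sqrt\varepsilon n$. Also, given the other samples, one sample exceeds $\sqrt\varepsilon n$ and makes $|J_0|\le\varepsilon n$ with probability at most $C\sqrt\varepsilon/L$.

Put $X(t)=\sum_{i=1}^qf(J_it)$. When $J_0>0$,
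$$\max X+\log(cJ_0/n)\le M_n\le\max X+\log2.\tag{4.2}$$
For the lower bound, let $z_*$ maximize the modulus of $\prod_{i\ge1}(1-z^{J_i})$ on the circle. At $z=(1-\frac1{2n})z_*$, Bernstein's inequality shows that this product keeps half its modulus, and $|1-z^{J_0}|\ge cJ_0/n$. Apply the maximum principle.

### 4.2 Good environments

Sort the samples by $x_i=\lceil\log J_i\rceil$, breaking ties by their original labels, and put $x_0=0$. We call $x=(x_i)$ the *environment*. Given $x$, the $J_i$ are independent harmonic samples from $(e^{x_i-1},e^{x_i}]$. Let
$$\mu(u)=e^{sf(u)-\lambda},$$
a probability density on $\mathbb T$. Its Fourier coefficients are even and satisfy the classical recurrence
$$\hat\mu(0)=1,\qquad\hat\mu(h)=\frac{h-1-s/2}{h+s/2}\,\hat\mu(h-1)\quad(h\ge1).\tag{4.3}$$
For integers $1\le j\le\lceil L\rceil$, put $q_j=\#\{i\ge1:x_i\le j\}$ and
$$\mathfrak M_j=\{t:\|ht\|\le e^{-j+\sqrt j}\text{ for some }1\le h\le e^{\sqrt j}\}.$$
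Take $T=\lfloor k/2\rfloor$ and $N$ as in Section 3. Call $x$ *$K$-good* if the following hold, where $c_1>0$ is a small constant.

**(E1)** The sequences $w_i=(x_i-i/\kappa)/\sigma$ and $w_i'=(x_{q-i}-L+i/\kappa)/\sigma$, $0\le i\le T$, are $K$-good.

**(E2)** For all $j$, $\ \mathbb E\big[\int_{\mathfrak M_j}\prod_{1\le i\le q_j}\mu(J_it)\,dt\mid x\big]\le Ke^{-c_1j}$.

**Lemma 8.** $\lim_{K\to\infty}\liminf_n\mathbb P(x\text{ is }K\text{-good})=1$.

*Proof.* (E1) Let $\mathsf H=\sum_{j\le e^{\lceil L\rceil}}1/j$. Generate each sample from a uniform point $\Theta\in[0,\mathsf H]$, as the least $J$ with $\sum_{j\le J}1/j\ge\Theta$. Then $x_i$ is within $O(1)$ of the $i$-th smallest point.

Let $g_m$ be the density of a sum of $m$ exponentials of rate $\kappa$. Relative to iid exponentials, any $m$ of the $q+1$ spacings, with sum $v$, have density
$$g_{q+1-m}(\mathsf H-v)/g_{q+1}(\mathsf H).\tag{4.4}$$
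Since $\kappa\mathsf H=q+O(1)$, Stirling's formula shows that this is bounded for $m\le2q/3$. It tends to $1$ in probability for $m=o(q)$.

For iid exponentials, Sakhanenko couplings on the blocks $I_l$ produce a Brownian motion with error $O_{\mathbb P}(1)(1+t)^{1/4}$. Apply the same coupling kernels to the first $T+1$ spacings, and separately to the last $T+1$ in reverse order. The density bound gives (E1).

(E2) Let $J$ be harmonic on $[1,e^j]$. We claim that
$$\sup_t\mathbb E\mu(Jt)\le e^{\mathfrak b}(1+C/j),\qquad\text{where }\kappa\mathfrak b\le1-c.$$
We use Young's inequality $\sum_{l\le m}l^{-1}\cos l\theta\ge-1$. For $s\le2$, the coefficients $\hat\mu(h)$, $h\ne0$, are nonpositive, and they sum to $-1$ because $\mu(0)=0$. This gives the claim with $\mathfrak b=0$. For $s>2$, use $|1-e(u)|^s\le2^{s-2}|1-e(u)|^2$ to get $\mathfrak b=(s-1)\log2-\lambda$. This is less than $s\lambda'-\lambda=1/\kappa$, because
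$$s(\log2-\lambda')=s\int_0^\infty\frac{e^{-sv}}{1+e^v}\,dv<\tfrac12<\log2.$$

Given $q_j$, the samples up to $e^j$ are iid copies of $J$, up to order. Also $|\mathfrak M_j|\le2e^{-j+2\sqrt j}$. So for large $j$, on $\{q_j\le\kappa j+j^{3/4}\}$, the integral in (E2) has mean at most $e^{-2c_1j}$ given $q_j$. Chernoff's bound, Markov's inequality and a union bound handle all large $j$. For bounded $j$, the count $q_j$ is tight and $\mu$ is bounded. ∎

**Convention.** Unless stated otherwise, we now fix a large $K$ and an arbitrary sequence of $K$-good environments, and $\mathbb P$ is the harmonic law given $x$. We take $n$ large. Choose paths as in (E1), with survival probabilities $U,U'$, and put
$$p=UU'/\sqrt L,\qquad\ell=\log(1/p)=O(\log q),\qquad d_i=1+\min(i,q-i).$$
Condition (E1) implies
$$|x_i-i/\kappa|\le C\min(\sqrt q,d_i^{2/3}),\qquad J_i\le Cne^{-c(q-i)},\qquad\sum_{1\le l\le i}J_l\le Cd_ie^{x_i}\qquad(1\le i\le q).\tag{4.5}$$

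### 4.3 The walk

For $u\in\mathbb T^q$ and a real parameter $y$, define
$$S_i(u)=x_i-\sum_{l=1}^i\log\mu(u_l),\qquad\bar S_i(u)=S_i(u)-(\ell+y)\mathbf 1_{i>T}.$$
For an angle $t$, put $u(t)=(J_it)_{1\le i\le q}$ and $S_i(t)=S_i(u(t))$. Then
$$sX(t)=x_q+\lambda q-\ell-y-\bar S_q(t).\tag{4.6}$$
The increments of $S$ are bounded below. With $\xi_l=-s(f(u_l)-\lambda')/\sigma$, we have for $i\le T$
$$S_i=\sigma\Big(w_i+\sum_{l\le i}\xi_l\Big),\qquad S_{q-i}-S_q=\sigma\Big(w_i'-w_0'-\sum_{l>q-i}\xi_l\Big).$$
If $u_l$ has density $\mu$, then $\xi_l$ has mean $0$ and variance $1$. So Lemma 7 applies from both ends.

In the next two lemmas, the constants do not depend on $y$ as long as $|y|\le\log q$.

**Lemma 9.** Let $b,b'<N$ and $v\ge0$. Start the walk at time $b$ from a value with $|S_b|\le v$. Let $u_i$, $b<i\le q-b'$, be independent, and assume (3.5) with $d_i^{-2}$ in place of $i^{-2}$. Let
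$$\mathcal B=\{|\bar S_{q-b'}|\le v,\ \ \bar S_i\ge-v-d_i^{1/3}\text{ for }b\le i\le q-b'\},\qquad\Gamma=(2+b+b'+v)^C.$$

(a) $\mathbf P(\mathcal B)\le\Gamma p$. This uses only the constraints with $i\le N$ or $i\ge q-N$. It also holds given any $q/10$ of the phases with $N<i\le q-N$.

(b) The probability that $\mathcal B$ holds and some $i\in(b,q-b']$ has $\bar S_i<2d_i^{1/3}-z$ or $|f(u_i)|>z+\frac12d_i^{1/10}$ is at most $\Gamma z^{-c}p$.

*Proof.* (a) Apply Lemma 7(a) with horizon $N$ at each end. At least $q/5$ increments remain free. By the Berry–Esseen theorem, they put $\bar S_{q-b'}$ in $[-v,v]$ with probability at most $C(1+v)/\sqrt q$, whatever the other increments are.

(b) By (a) we may assume $z\ge C(1+v)$. For a failure at $i\le T$, use Lemma 7(b) with horizon $T$ from the left, and Lemma 7(a) with horizon $N$ from the right. Again $q/5$ increments remain free. For a failure at $i>T$, exchange the two ends. The jump $\ell+y=O(\log q)$ is absorbed by the term $Ki^{1/3}$ in $\mathcal D$. ∎

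Define the set of *regular* phase vectors by
$$\mathcal A(z)=\{u:\ \bar S_q\le z,\ \ \bar S_i\ge d_i^{1/3}-z\text{ and }|f(u_i)|\le z+d_i^{1/10}\text{ for all }i\}.$$
Let $\mathcal A_{>b}(z)$ be its projection on the coordinates $i>b$.

**Lemma 10.** For each sufficiently large fixed $z$, and $0\le b\le q$,
$$n|\mathcal A(z)|\ge ce^y,\qquad n|\mathcal A_{>b}(z)|\le C\exp\big(x_b-\tfrac12d_b^{1/3}+y\mathbf 1_{b\le T}\big).$$

*Proof.* Let the $u_i$ be iid with density $\mu$. Relative to this law, Lebesgue measure on the coordinates $i>b$ has density
$$e^{x_b-x_q}e^{S_q-S_b}.\tag{4.7}$$
Note that $e^{x_q}\asymp n$.

*Upper bound.* On $\mathcal A(z)$ we have $S_q-S_b\le2z-d_b^{1/3}+(\ell+y)\mathbf 1_{b\le T}$. This suffices for $b\ge N$, since $\ell=O(\log q)$. For $b<N$, split according to the integer $j\ge d_b^{1/3}-z-1$ for which an admissible prefix has $S_b\in[j,j+1)$. By Lemma 9(a), the mean of $e^{S_q-S_b}$ on $\mathcal A_{>b}(z)$ is at most $C\sum_je^{\ell+y-j}(2+b+|j|)^Cp$. This gives the bound.

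*Lower bound.* We need $\mathbf P(\mathcal A(z),\bar S_q\in[0,1])\ge cp$. Apply Lemma 7(c) at both ends, with horizon $N$. Choose $A$ large compared with the constant in $|x_i-i/\kappa|\le C\sqrt q$.

It then suffices that the $m=q-2N$ middle steps $\sigma\xi_i$ do the following. Their sum lies in a prescribed interval $[\alpha,\alpha+1]$ with $\alpha=O(\sqrt q)$, and their partial sums stay above $\min(0,\alpha)-\sqrt q$. The bounds on the individual middle steps fail with probability $o(1/q)$.

Fix a small $\eta$. By Donsker's theorem, with probability at least $c(\eta)$ the first $(1-\eta)m$ steps respect the constraint and end within $\sqrt{\eta m}$ of $\alpha$. By the local limit theorem, the remaining steps hit the interval with probability at least $c/\sqrt{\eta m}$. They do so while moving farther than $\sqrt q/2$ with probability at most $C\eta/\sqrt{\eta m}$: use Kolmogorov's inequality on one half of these steps and Berry–Esseen on the other. For small $\eta$, the middle event therefore has probability at least $c/\sqrt q$. ∎

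## 5. Resonances and the upper bound

Given a large integer parameter $a$, put
$$R_i=\exp\big((d_i\vee a)^{1/5}\big),\qquad\varepsilon_i=1\big/\big\lceil\exp\big((d_i\vee a)^{1/6}\big)\big\rceil.$$
For index $i$, divide $\mathbb T$ into *cells* of length $\varepsilon_i$. A tuple $t\in\mathbb T^m$ is *resonant at $i$* if
$$\|h\cdot t\|\le R_ie^{-x_i}\quad\text{for some }h\in\mathbb Z^m\text{ with }0<|h|_\infty\le R_i.\tag{5.1}$$
It is *$a$-generic* if it is resonant at no $i>a$. The following facts hold when $a$ is large in terms of $m$ and $z$. Their constants do not depend on $a$.

**(R1) Measure.** Given $t_1,\dots,t_{m-1}$, the set of $t_m$ satisfying (5.1) with $h_m\ne0$ has measure at most $CR_i^{m+1}e^{-x_i}$. By (4.5), the sum of these bounds over $i>a$ is at most $Ce^{-x_a+a^{1/4}}$.

**(R2) Equidistribution.** Let $J$ be harmonic on a subinterval of $(e^{x_i-1},e^{x_i}]$ of logarithmic length at least $a^{-2}$. Suppose $t$ is not resonant at $i$, which forces $e^{x_i}>2R_i$. Summation by parts gives $|\mathbb Ee(Jh\cdot t)|\le Ca^2/R_i$ for $0<|h|_\infty\le R_i$. By Erdős–Turán–Koksma, the law of $Jt$ has discrepancy at most $R_i^{-1/2}$. Hence each product of $m$ cells has probability $(1+O(R_i^{-1/3}))\varepsilon_i^m$. Also $\sum_iR_i^{-1/3}\to0$ as $a\to\infty$, uniformly in $n$.

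**(R3) Stability.** Let $u\in\mathcal A(z)$, and let each $u_i'$ lie in the cell of $u_i$. Then
$$\sum_i|f(u_i)-f(u_i')|\le C\sum_i\varepsilon_ie^{z+d_i^{1/10}}\le a^{-2},\qquad\text{so }u'\in\mathcal A(z+1).$$

Fix $y$, and put
$$\mathcal L(z)=\{t:\bar S_q(t)\le z\},\qquad\mathcal H(z)=\{t:u(t)\in\mathcal A(z)\}\subset\mathcal L(z).$$

**Proposition 11.** For $z\ge0$, $\ \mathbb P\big(\bar S_i(t)<-z-d_i^{1/3}\text{ for some }t,i\big)\le(2+z)^Ce^{-z}$.

**Proposition 12.** For fixed $z_0$ and $\delta>0$, $\ \lim_{z\to\infty}\limsup_n\mathbb P\big(n|\mathcal L(z_0)\setminus\mathcal H(z)|>\delta\big)=0$.

*Preparation.* Fix a large $a$. Let $\mathrm{Res}_b$ be the set of angles resonant at $b$, and let $\mathrm{Res}_0=\mathbb T$. For every $A$,
$$\mathbb E\int_{\mathrm{Res}_b}e^{x_b-S_b(t)}(2+b+|S_b(t)|)^A\,dt\le C_Ae^{-cb}.\tag{5.2}$$
Indeed, $S_b\ge-Cb$, so the integrand is at most $C(2+b)^A\big(1+\prod_{1\le l\le b}\mu(J_lt)\big)$. For large $b$ and $j=x_b-1$, (4.5) gives $\mathrm{Res}_b\subset\mathfrak M_j$ and $0\le b-q_j\le Cb^{2/3}$. Since $\mu$ is bounded, (E2) gives (5.2).

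Define
$$\mathbf Q_i(\mathcal E)=\int_{\mathbb T}\mathbb E[e^{x_i-S_i(t)};\mathcal E]\,dt.$$
We split this integral by the last index $b\le i$ at which $t$ is resonant, with $b=0$ if there is none. The weight is $e^{x_b-S_b}\prod_{b<l\le i}\mu(J_lt)$.

The functions $\mu$, $\mu f$ and $\mu f^2$ have bounded variation, and each $\mu|f|^m$ is bounded. So by the discrepancy bound in (R2), the product over $l>b$ is a bounded multiple of a probability density. Under that density the $\xi_l$ are independent and satisfy the hypothesis of Lemma 9. In particular, (5.2) shows that $\mathbf Q_i$ has bounded mass.

*Proof of Proposition 11.* Let $i$ be the first index at which the barrier is crossed for some $t$. Apply Bernstein's inequality to $\prod_{1\le l\le i}(1-z^{J_l})$, using (4.5). On an arc of length $ce^{-x_i}/d_i$ we get $\bar S_i\le-z-d_i^{1/3}+C$, while all earlier constraints hold. Call this pointwise event $\mathcal E_i$. By Markov's inequality, index $i$ contributes at most
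$$Cd_i\,e^{-z-d_i^{1/3}}\,e^{\ell\mathbf 1_{i>T}}\,\mathbf Q_i(\mathcal E_i).$$
For $i\le q-N$ we have $e^{\ell\mathbf 1_{i>T}}\le(1+d_i)^C$ and $\mathbf Q_i(\mathcal E_i)\le C$.

For $i>q-N$, the event $\mathcal E_i$ also gives $\bar S_i\ge\bar S_{i-1}-C\ge-z-d_i^{1/3}-C$. Angles with $b\ge N$ contribute $O(e^{-cN})=O(p)$ to $\mathbf Q_i(\mathcal E_i)$. For $b<N$, apply Lemma 9(a) given $J_1,\dots,J_b$, and then (5.2). This yields $\mathbf Q_i(\mathcal E_i)\le(2+z+d_i)^Cp$. Sum over $i$. ∎

*Proof of Proposition 12.* By Proposition 11, we may impose $\bar S_i\ge-z_1-d_i^{1/3}$ for all $i$, with $z_1$ large and fixed. The mean of $n|\mathcal L(z_0)\setminus\mathcal H(z)|$ on this event is at most $Cp^{-1}\mathbf Q_q(\mathcal E)$. Here $\mathcal E$ says that this barrier holds, $\bar S_q\le z_0$ and $u(t)\notin\mathcal A(z)$.

As in the previous proof, angles with $b>\sqrt z$ contribute at most $Ce^{-c\sqrt z}p$ to $\mathbf Q_q(\mathcal E)$. Let $b\le\sqrt z$, with $z$ large. There are three cases.

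- A failure of regularity after index $b$ contributes at most $Cz^{-c}p$, by Lemma 9(b) and (5.2).
- The barrier in $\mathcal A(z)$ cannot fail at an index $i\le b$, since $2d_i^{1/3}+z_1\le z$.
- If $|f(u_i)|>z$ for some $i\le b$, then $S_b\ge sz-C\sqrt z$. The weight $e^{x_b-S_b}$ and Lemma 9(a) bound this contribution by $Ce^{-cz}p$. ∎

## 6. Several angles

**Proposition 13.** Fix $m$, $y$ and a large $z$.

(a) $\mathbb E(n|\mathcal H(z)|)^m\le C$.

(b) Let $a_n,\omega_n\to\infty$ with $a_n\le T/2$. Consider the $m$-tuples in $\mathcal L(z)\cap(0,\frac12)$ whose pairwise distances are at least $\omega_n/n$ and which are not $a_n$-generic. Their measure is $o_{\mathbb P}(n^{-m})$.

*Proof.* (a) Fix a large $a$. For $v\le m$, let $b_v$ be the last index at which $(t_1,\dots,t_v)$ satisfies (5.1) with $h_v\ne0$. Put $b_v=0$ if there is none.

At each index $i$, the subtuple $(t_v:b_v<i)$ is not resonant. Otherwise the last nonzero coefficient of a relation would contradict the definition of $b_v$. By (R2), the cells of all phases $J_it_v$ with $i>b_v$ are therefore jointly uniform, up to a bounded factor. By (R3),
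$$\mathbb P(t_1,\dots,t_m\in\mathcal H(z))\le C\prod_v|\mathcal A_{>b_v}(z+1)|.$$
Integrate over $t_m,\dots,t_1$ in turn, using (R1) and Lemma 10. The tuples with given $(b_v)$ contribute at most
$$C\prod_vR_{b_v}^{m+1}e^{-d_{b_v}^{1/3}/2}\le C\prod_ve^{-d_{b_v}^{1/3}/3}\tag{6.1}$$
to $\mathbb E(n|\mathcal H(z)|)^m$. This is summable, which proves (a).

(b) *Step 1: reduction to one bounded relation.* By Proposition 12 and (a), $n|\mathcal L(z)|$ is tight, and it suffices to prove the assertion for $\mathcal H(z)$, for every large $z$.

Keep $a$ fixed as in (a). A tuple that is not $a_n$-generic is resonant, for the parameter $a$, at some index greater than $a_n$. Indeed, the two notions agree where $d_i\ge a_n$, and a resonance at $i>q-a_n$ implies one at $T$. So $\max_vb_v>a_n$.

By (6.1), we may assume that all $d_{b_v}\le D$, for a large fixed $D$. Then some $b_v\ge q-D$. Take the first such $v$. By (a) we may ignore the coordinates after $v$. We are left with tuples $t=(t_1,\dots,t_v)$ for which $(t_1,\dots,t_{v-1})$ is resonant at no $i>D$, and
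$$\|h\cdot t\|\le C/n,\qquad|h|_\infty\le C,\qquad h_v\ne0.$$
These tuples have measure $O(1/n)$.

If $h_1=\dots=h_{v-1}=0$, then $t_v\in\mathrm{Res}_{b_v}$. This case is negligible, since (5.2) gives $n\,\mathbb E|\mathcal H(z)\cap\mathrm{Res}_{b_v}|\le q^Ce^{-cq}$. So assume that $h_l\ne0$ for some $l<v$, say $l=1$.

*Step 2: tilting.* Let $\tilde{\mathbb P}$ tilt each $J_i$, $i>D$, by $\prod_{l<v}\mu(J_it_l)$. The product of the normalizers is bounded, by (R2) and the Hölder continuity of $\mu$. For $t_l\in\mathcal H(z)$ we have $\prod_{i>D}\mu(J_it_l)\ge cnp$. Hence
$$\mathbb P(t_1,\dots,t_v\in\mathcal H(z))\le q^Cn^{-(v-1)}\,\tilde{\mathbb P}(t_v\in\mathcal H(z)).$$
It remains to show that the last probability is at most $e^{-cq}$.

If $t_v\in\mathcal H(z)$, then $S_q-S_{T+1}\le2z$ at $t_v$. By (4.5) and $f\le\log2$,
$$\sum_{T<i\le q-\sqrt q}\big(f(J_it_v)-\lambda'\big)\ge-C\sqrt q.$$
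By Hoeffding's inequality, it suffices to find $A,c>0$ such that, for all these $t$ and $i$,
$$\tilde{\mathbb E}[f(J_it_v)\vee(-A)]\le\lambda'-c.\tag{6.2}$$

*Step 3: the limiting phase law.* Suppose that (6.2) fails along a sequence with $n\to\infty$, $A\to\infty$ and $c\to0$. Pass to a subsequence on which $h$ is constant, $s$ converges, and the untilted law of $J_it$ converges to a law $\pi$ on $\mathbb T^v$. Let $g\in\mathbb Z^v$.

If $g$ is not parallel to $h$, then $h_vg-g_vh$ is a nonzero vector with last coordinate $0$. Hence $|h_v|\,\|g\cdot t\|\ge R_ie^{-x_i}-C/n$, and $\hat\pi(g)=0$.

If $g$ is parallel to $h$, then $g\cdot t$ is within $O(1/n)$ of a fraction with denominator $h_v$. Along a further subsequence, $\|g\cdot t\|$ is either $O(1/n)$ or bounded below. Since $J_i/n\to0$, we get $\hat\pi(g)=1$ in the first case and $\hat\pi(g)=0$ in the second.

The vectors of the first kind form a cyclic group $\mathbb Zh^*$ containing $h$. So $\pi$ is Haar measure on $\{u:h^*\cdot u=0\}$, with $h_1^*h_v^*\ne0$ and $\|h^*\cdot t\|=O(1/n)$.

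*Step 4: entropy.* Let $\nu$ be the density of $u_v$ under $\prod_{l<v}\mu(u_l)\,d\pi$. The failure of (6.2) gives $\int f\nu\ge\lambda'$, that is, $\int\nu\log\mu\ge\int\mu\log\mu$.

Under $\prod_{1<l<v}\mu(u_l)\,d\pi$, both $u_1$ and $u_v$ are uniform, and $\nu(u_v)$ is the conditional mean of $\mu(u_1)$ given $u_v$. Gibbs' inequality and Jensen's inequality give
$$\int\nu\log\mu\le\int\nu\log\nu\le\int\mu\log\mu.$$
So equality holds in the first inequality, and $\nu=\mu$.

In particular $\hat\nu(1)\ne0$. This forces $|h_v^*|=1$, and then $|\hat\mu(1)|=|\hat\nu(1)|=\prod_{l<v}|\hat\mu(h_l^*)|$. By (4.3), $|\hat\mu(j)|<|\hat\mu(1)|<1$ for $|j|\ge2$. Therefore $|h_1^*|=1$ and the coordinates between $1$ and $v$ vanish. This means $\|t_v\pm t_1\|=O(1/n)$. On $(0,\frac12)$ we have $\|t_v+t_1\|\ge|t_v-t_1|\ge\omega_n/n$, a contradiction. ∎

## 7. Proofs of Theorems 1 and 2

### The lower bound

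Fix $z$ as in Lemma 10. We choose a large $a$, and then a large $y$. Condition on $J_1,\dots,J_a$. Let $E$ be the set of $a$-generic angles with $\sum_{1\le i\le a}f(J_it)\ge-4a\int|f|$. By Markov's inequality and (R1), $|E|\ge1/2$.

Using extra randomness, let $\hat u_i(t)$ be uniform on $\mathbb T$ for $i\le a$, and uniform on the cell of $J_it$ for $i>a$, independently. Put
$$V(t)=n\,\mathbb P(\hat u(t)\in\mathcal A(z)\mid J),\qquad V=\int_EV(t)\,dt,\qquad\mathsf v=n|\mathcal A(z)|\ge ce^y.$$
Write $o_a(1)$ for a quantity that tends to $0$ as $a\to\infty$, uniformly in $y$ and $n$. By (R2), $\mathbb EV(t)=(1+o_a(1))\mathsf v$ on $E$. For $a$-generic pairs, $\mathbb EV(t_1)V(t_2)=(1+o_a(1))\mathsf v^2$.

Any other pair in $E^2$ has $b_2=b>a$, in the notation of Section 6. For such a pair, (R2) gives $\mathbb EV(t_1)V(t_2)\le2\mathsf v\,n|\mathcal A_{>b}(z)|$. By (R1) and Lemma 10, these pairs contribute at most
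$$C\mathsf v\sum_{b>a}R_b^3\,e^{-d_b^{1/3}/2+y\mathbf 1_{b\le T}}\le\mathsf v\big(o_a(1)e^y+C(a)\big).$$
Chebyshev's inequality gives $\mathbb P(V=0)\le o_a(1)+C(a)e^{-y}$, which is as small as we wish.

If $V>0$, then (R3), (4.6) and the definition of $E$ give
$$s\max X\ge x_q+\lambda q-\ell-y-z-Ca.$$
Proposition 11 supplies the matching upper bound. Therefore
$$s\max X=L+\lambda k+\log p+O_{\mathbb P}(1).\tag{7.1}$$

### Proof of Theorem 2

Inserting $J_0$ among the other lengths moves each order statistic by at most one rank. Consecutive terms of a $K$-good sequence differ by $O((1+i)^{1/4})$. So $w^+$ and $w^-$ are good sequences for the same paths as $w$ and $w'$, with a larger constant. By Lemma 7(d), $\Pi(w^+)\Pi(w^-)\asymp UU'$. Now combine (7.1) with Lemma 8, (4.1) and (4.2). ∎

### Proof of Theorem 1

Here the environment is random again. Let $W,W'$ be the paths built from the spacings in Lemma 8. Lemma 7(d) applies to any associated path, so it applies to these. Choose $4^l\asymp\log q$ and $4^m\asymp q/\log q$. By (2.2),
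$$-\log\Pi(w^+)=F_W(l,m)+O_{\mathbb P}(\log\log q),$$
and likewise for $w^-$ and $W'$. The errors are $o_{\mathbb P}(\sqrt{\log L})$.

The couplings were made block by block. So $F_W(l,m)$ and $F_{W'}(l,m)$ depend only on independent auxiliary randomness and on the spacings whose rank from the relevant end lies in $(4^l,4^m]$. By (4.4), the first and last $4^m$ spacings are jointly within $o(1)$ of iid exponentials in total variation. By Theorem 4, the two variables are asymptotically independent Gaussians, with mean $\gamma(\beta)\log L+o(\sqrt{\log L})$ and variance asymptotic to $\tau(\beta)^2\log L$.

It remains to condition on $J_0>0$. By (4.5), all but the $4^l$ largest samples have total $o_{\mathbb P}(n)$. By (4.1), the event $\{J_0>0\}$ therefore differs with probability $o(1)$ from an event determined by the last $4^l$ spacings. It is thus asymptotically independent of the two variables, and its probability is bounded below. The conditioning does not change their limit, and Theorem 2 completes the proof. ∎

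## 8. Proof of Theorem 3

We return to a fixed sequence of $K$-good environments. Let $a=q_r$, so that $a\sim\kappa r$, and use this $a$ to define cells and genericity. Let $\mathcal G$ record $J_i$ for $1\le i\le a$, and $\lceil r\log J_i\rceil$ for $i>a$. Given $\mathcal G$, the samples are independent, and (R2) applies to those with $i>a$. Put
$$Q(t)=e^{-\bar S_q(t)/s}|1-e(J_0t)|=e^{(y+\ell-x_q-\lambda q)/s}\prod_{i=0}^q|1-e(J_it)|.$$
This is an even function, and it is the modulus of a polynomial of degree $O(n)$. We will find the asymptotics of
$$G_n(y)=\mathbb P(\max Q\le1\mid\mathcal G).$$

### Step 1. A weight that counts peaks

Fix a small $\delta>0$ and a large $z$. Let $\omega=\sqrt{\log r}$ and
$$\chi(v)=\min(1,(v-1)_+/\delta),\qquad\psi(v)=\min(1,(4v-1)_+).$$
For a continuous function $g\ge0$ on $[-\omega,\omega]$, define
$$\Phi(g)=\chi(\max g)\,\frac{\psi(g(0))}{\delta\vee\int_{-\omega}^\omega\psi(g(v))\,dv}.$$
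This functional is bounded by $1/\delta$ and is $C\omega$-Lipschitz in the supremum norm.

Put $\tilde J_i=0$ for $1\le i\le T$, put $\tilde J_i=e^{\lceil r\log J_i\rceil/r}$ for $i>T$, and put $\tilde J_0=n-\sum_{i\ge1}\tilde J_i$. These numbers are $\mathcal G$-measurable. For $u\in\mathbb T^q$, let $u_0=nt-\sum_{i\ge1}u_i$ and
$$g_{t,u}(v)=e^{(y+\ell-x_q-\lambda q)/s}\prod_{i=0}^q|1-e(u_i+\tilde J_iv/n)|.$$
If $u\in\mathcal A(z)$ lies in the same cells as $u(t)$, then
$$\sup_{|v|\le\omega}|g_{t,u}(v)-Q(t+v/n)|\le e^{C\omega}/r=o(1/\omega).\tag{8.1}$$
To see this, factor out $e^{-\bar S_q/s}$, which is bounded and is stable by (R3). Each $i\ge1$ then leaves the factor
$$|\cos(\pi\tilde J_iv/n)+\cot(\pi u_i)\sin(\pi\tilde J_iv/n)|.$$
We have $|\cot\pi u_i|\le Ce^{d_i^{1/10}}$. By (4.5), this factor is at most $1+C\omega e^{-c(q-i)}$. Replacing $(u_i,\tilde J_i)$ by $(J_it,J_i)$ changes these factors by $O(\omega/r)$ in total. It changes the factor $i=0$ by $O(\omega/r)$. This proves (8.1).

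Now let $\hat u_i(t)=J_it$ for $1\le i\le a$, and let $\hat u_i(t)$ be uniform on the cell of $J_it$ for $i>a$. Redefine $V$, and define $\vartheta$, by
$$V(t)=n\,\mathbb E\big[\mathbf 1_{\mathcal A(z)}(\hat u)\,\Phi(g_{t,\hat u})\mid J\big],\qquad\vartheta(t)=\mathbb P(\hat u\in\mathcal A(z)\mid J).$$
By (R3) and (8.1),
$$\mathbf 1_{\mathcal H(z-1)}\le\vartheta\le\mathbf 1_{\mathcal H(z+1)},\qquad V(t)=n\vartheta(t)\big\{\Phi(Q(t+\cdot/n))+o(1)\big\}.\tag{8.2}$$
Let $Y_m$ be the integral of $V(t_1)\cdots V(t_m)$ over the $a$-generic tuples in $(0,\frac12)^m$, and let $Y_0=1$. By Proposition 13(a), each $Y_m$ is bounded in $L^2$.

### Step 2. Conditional moments

With $u_i=J_it$ for $1\le i\le a$, define the $\mathcal G$-measurable quantities
$$I_y(t)=n\int\mathbf 1_{\mathcal A(z)}(u)\,\Phi(g_{t,u})\,du_{a+1}\cdots du_q,\qquad\Lambda_y=\int_0^{1/2}I_y(t)\,dt.$$
For generic tuples, (R2) gives $\mathbb E[\prod_lV(t_l)\mid\mathcal G]=(1+o(1))\prod_lI_y(t_l)$, uniformly.

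Lemma 10 gives $I_y\le Ce^{x_a-a^{1/3}/2}$. So by (R1), the integral of $I_y(t_l)$ over the $t_l$ that break genericity, given $t_1,\dots,t_{l-1}$, is uniformly $o(1)$. The case $m=1$ now shows that $\Lambda_y=O_{\mathbb P}(1)$. For every $m$ we obtain
$$\mathbb E[Y_m\mid\mathcal G]=\Lambda_y^m+o_{\mathbb P}(1).\tag{8.3}$$

### Step 3. Dependence on the level

We claim that, for each fixed $y$,
$$\Lambda_y=e^y\Lambda_0+o(1).\tag{8.4}$$
Let $u_i$, $i>a$, be iid with density $\mu$. By (4.7),
$$I_y(t)=e^y\cdot ne^{x_a-x_q-S_a}\cdot p^{-1}\mathbf E\big[e^{\bar S_q}\mathbf 1_{\mathcal A(z)}\Phi(g_{t,u})\big].$$
The constraints on the first $a$ phases do not involve $y$. When they hold, $|S_a|\le Ca^2$ and $ne^{x_a-x_q-S_a}\le e^{Ca}=q^{o(1)}$. It therefore suffices to show that the expectation changes by $O(q^{-c}p)$ when $y$ is replaced by $0$.

Drop the constraints of $\mathcal A(z)$ at the indices in $\mathcal W=(T-q^{1/4},T]$. Since the increments of $S$ are bounded below, the remaining constraints keep $S_i\ge0$ on $\mathcal W$. Lemma 9(b), with $q^{1/20}$ in place of $z$, shows that dropping them changes the expectation by $O(q^{-c}p)$.

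The integrand now depends on $y$ and on the phases in $\mathcal W$ only through
$$\Big(y+s\sum_{i\in\mathcal W}f(u_i),\ \sum_{i\in\mathcal W}u_i\Big)\in\mathbb R\times\mathbb T.\tag{8.5}$$
By Lemma 9(a), its mean given these phases is at most $a^Cp$.

The sum of two copies of $(f(u_i),u_i)$ has a density bounded below on some rectangle, because $f'$ is not constant. So, except with probability $O(e^{-c|\mathcal W|})$, the sum in (8.5) contains $c|\mathcal W|$ independent summands that are uniform on this rectangle. Their two coordinates are independent, and the sum of their first coordinates has a unimodal density bounded by $C|\mathcal W|^{-1/2}$. Changing $y$ therefore changes the law of (8.5) by $O(q^{-1/8})$ in total variation. This proves (8.4).

### Step 4. Clusters

Let $\mathcal L=\mathcal L(z+1)\cap[0,\frac12]$. With probability tending to one:

- no point of $\mathcal L$ is within $2\omega/n$ of $0$ or $\frac12$;
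- no two points of $\mathcal L$ have distance in $[\omega/(2n),2\omega/n]$.

Indeed, by Proposition 11 and Bernstein's inequality, outside an event of arbitrarily small probability the $c/n$-neighborhood of $\mathcal L$ lies in $\mathcal L(z+2)$. A violation would then give a set of points of measure at least $c/n$, or a set of separated pairs of measure at least $c/n^2$, all resonant at $T$. Proposition 13(b) excludes both.

Hence $\mathcal L$ splits into clusters $\mathcal K$ of diameter at most $\omega/(2n)$, at mutual distances greater than $2\omega/n$. Since $Q\le2e^{-\bar S_q/s}$, the clusters contain $\{Q>1/4\}\cap[0,\frac12]$. For $t\in\mathcal K$, the window $t+[-\omega,\omega]/n$ contains $\mathcal K$ and meets no other cluster. Therefore
$$\alpha_{\mathcal K}:=n\int_{\mathcal K}\vartheta(t)\Phi(Q(t+\cdot/n))\,dt=\chi\big(\max_{\mathcal K}Q\big)\frac{n\int_{\mathcal K}\vartheta\,\psi(Q)}{\delta\vee n\int_{\mathcal K}\psi(Q)}\in[0,1].$$

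A tuple with two points in one cluster is not generic. The nongeneric tuples from distinct clusters are negligible by Proposition 13(b). With (8.2), this gives
$$Y_m=m!\,e_m(\alpha)+o_{\mathbb P}(1),$$
where $e_m$ is the $m$-th elementary symmetric function.

Bonferroni's inequality states that $|\prod(1-\alpha_{\mathcal K})-\sum_{l<m}(-1)^le_l|\le e_m$. Replace each $e_l$ by $Y_l/l!$, and take conditional expectations using the $L^2$ bounds. Apply (8.3) and (8.4), and then let $m\to\infty$. We obtain
$$\mathbb E\Big[\prod_{\mathcal K}(1-\alpha_{\mathcal K})\ \Big|\ \mathcal G\Big]=\exp(-\Lambda_0e^y)+o_{\mathbb P}(1).\tag{8.6}$$

### Step 5. Conclusion

If $\max Q\le c/\delta$, Bernstein's inequality gives $n\int_{\mathcal K}\psi(Q)\ge\delta$ for every cluster with $\max_{\mathcal K}Q\ge1$. In that case, by (8.2),
$$\sum_{\mathcal K}\big|\alpha_{\mathcal K}-\chi(\max_{\mathcal K}Q)\big|\le\delta^{-1}n\,|\mathcal L(s\log8)\setminus\mathcal H(z-1)|.$$
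By Proposition 11, the condition on $\max Q$ holds with high probability when $\delta$ is small. By Proposition 12, the right side is then small in probability when $z$ is large. Moreover,
$$\mathbf 1_{\{\max Q\le1\}}\le\prod_{\mathcal K}\big(1-\chi(\max_{\mathcal K}Q)\big)\le\mathbf 1_{\{\max Q\le1+\delta\}}.$$

Apply (8.6) at $y$ and at $y+s\log(1+\delta)$. Given $\varepsilon>0$ and finitely many values of $y$, we can thus choose $\delta$, and then $z$, so that for each of them
$$\limsup_n\mathbb E\big|G_n(y)-\exp(-\Lambda_0e^y)\big|\le\varepsilon.$$
A diagonal choice of $\delta$ and $z$ gives $\mathcal G$-measurable variables $\Lambda^{(n)}$ such that
$$G_n(y)-\exp(-\Lambda^{(n)}e^y)\to0\quad\text{in probability, for every rational }y.\tag{8.7}$$

Finally, restrict to the $\mathcal G$-measurable event $\{\tilde J_0\ge\varepsilon n\}$. Since $|\tilde J_0-J_0|\le Cn/r$, on this event $J_0\ge\varepsilon n/2$ surely. So the harmonic and permutation models have the same conditional law given $\mathcal G$, and
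$$G_n(y)=\mathbb P_{n,k}\big(sM_n\le x_q+\lambda q-\ell-y\mid\mathcal G_n\big).$$
By (7.1), (4.2) and (8.7), $\log\Lambda^{(n)}$ is tight on this event. By monotonicity, (8.7) then holds uniformly in real $y$. It follows that
$$s\mathfrak g_n=x_q+\lambda q-\ell+\log\Lambda^{(n)}+o_{\mathbb P}(1),$$
and both assertions of Theorem 3 hold on this event. By (4.1) and Lemma 8, letting $\varepsilon\to0$ and $K\to\infty$ completes the proof. ∎

## References

[CG] N. Cook and H. Gu, preprint on the maximum of Poissonian log-correlated fields (2026). Its result and its Conjecture 1.6 are cited here as described in [Lu].

[CMN] R. Chhaibi, T. Madaule and J. Najnudel, *On the maximum of the CβE field*, Duke Math. J. 167 (2018).

[CZ] N. Cook and O. Zeitouni, *Maximum of the characteristic polynomial for a random permutation matrix*, Comm. Pure Appl. Math. 73 (2020); arXiv:1806.07549.

[K] X. Kriechbaum, *Tightness for branching random walk in time-inhomogeneous random environment*, arXiv:2205.11643.

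[KN] L. Kuipers and H. Niederreiter, *Uniform Distribution of Sequences*, Wiley, 1974.

[LNPZ] G. Lambert, J. Najnudel, E. Paquette and O. Zeitouni, *The mass of the critical CβE chaos*, arXiv:2611.38764.

[Lu] Z. Lu, *Spectral extremes under exact cycle conditioning*, arXiv:2609.13331, version of November 30, 2026.

[MM1] B. Mallein and P. Miłoś, *Brownian motion and random walk above quenched random wall*, arXiv:1507.08578.

[MM2] B. Mallein and P. Miłoś, *Maximal displacement of a supercritical branching random walk in a time-inhomogeneous random environment*, arXiv:1507.08835.

[PZ] E. Paquette and O. Zeitouni, *The extremal landscape for the CβE ensemble*, Forum Math. Sigma 13 (2025).

[S] A. I. Sakhanenko, *Estimates in an invariance principle*, Trudy Inst. Mat. (Novosibirsk) 5 (1985). The inequality is restated in I. Waudby-Smith, M. Larsson and A. Ramdas, arXiv:2502.06188, Lemma 5.1.
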